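\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

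\title{Roots of bounded order and Zariski decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zariski decomposition, nef b-divisors, finite generation, Mori dream spaces}
\subjclass[2020]{14C20, 14E30, 14F18, 14G22}

\begin{document}

\begin{abstract}
We prove that, in characteristic $0$, a nef b-divisor whose coefficients have a common denominator descends to a birational model. Hence a pseudo-effective divisor has a rational Zariski decomposition on some model if and only if its asymptotic multiplicities have bounded denominators. We apply this to characterise finitely generated graded linear series and Mori dream spaces by conditions on one valuation at a time.
\end{abstract}

\maketitle

\section{Introduction}

Given a divisor $D$ on a projective variety $X$, one would like to remove its asymptotic base locus by a single modification, so that what remains is nef. This is possible on surfaces \cite{Zariski} and on Mori dream spaces \cite{HK}. In general the part to be removed can have irrational coefficients \cite{Cutkosky}, and there may be no suitable modification at all \cite[Thm.~IV.2.10]{Nakayama}.

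In \cite{HM}, Andreas Hochenegger and Elena Martinengo pull back Weil divisors along maps of Mori dream spaces by adjoining roots. One can attempt the same for a base locus. It has a multiplicity along each prime divisor $E$ over $X$, and if this multiplicity is rational, a root construction along $E$ makes it an integer. In this article we show that a bound on the order of these roots already forces the base locus to be a divisor on a single model.

For a graded subalgebra $R\subset\bigoplus_{m\ge0}H^0(X,mD)$ with $R\ne\kk$, put
\[
o_E(R)=\inf\{\ord_E(s)/m \mid m>0,\ 0\ne s\in R_m\}.
\]
We write $o_E(D)$ if $R$ is the whole section ring. For pseudo-effective $D$, Nakayama's multiplicity is $\sigma_E(D)=\lim_{\eps\downarrow0}o_E(D+\eps H)$ with $H$ ample. We say that $D$ has a \emph{rational Zariski decomposition} on a resolution $\mu\colon X'\to X$ if $N=\sum_{E\subset X'}\sigma_E(D)E$ is a $\QQ$-divisor and $\mu^*D-N$ is nef. Our main result follows; Theorem~\ref{thm:descent} is the general statement behind it.

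\begin{maintheorem}
Let $D$ be a Cartier divisor on a normal projective variety $X$, and let $E$ range over all prime divisors over $X$.
\begin{enumerate}
\item If $D$ is pseudo-effective, then it has a rational Zariski decomposition on some resolution if and only if the numbers $\sigma_E(D)$ are rational with a common denominator.
\item A graded subalgebra $R\neq\kk$ of $\bigoplus_m H^0(X,mD)$ is finitely generated if and only if the infima $o_E(R)$ are attained and have a common denominator.
\end{enumerate}
\end{maintheorem}

Rationality of the individual multiplicities does not suffice.

\begin{example}\label{ex:parabola}
Let $X=\PP^2$ with affine coordinates $x,y$. Let $R_m$ be spanned by the monomials $x^iy^j$ with $i+j\le m$ and $\sqrt i+\sqrt j\ge\sqrt m$. If $E$ is centred at the origin, with $a=\ord_E x$ and $b=\ord_E y$, then
\[
o_E(R)=\min_{0\le t\le1}\bigl(at^2+b(1-t)^2\bigr)=\frac{ab}{a+b}.
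\]
For all other $E$ we have $o_E(R)=0$. So each infimum is rational and attained by a monomial. But the denominators are unbounded, and $R$ is not finitely generated.
\end{example}

The key idea is to fibre $X$ by lines. Over each valuation of the base, integrality forces the base locus to consist of a fixed number of discs on the line. These discs have a discriminant. The discriminant is again a base locus with bounded denominators, now on the base, so induction applies to it. After adjoining roots of the discriminant, a vanishing theorem shows that the discs are governed by a coherent sheaf.

For surfaces, the first statement is part of Zariski's theorem. In higher dimension, Alex K\"uronya and Catriona Maclean \cite{KM} constructed Zariski decompositions as b-divisors. S\'ebastien Boucksom and Mattias Jonsson \cite{BJ} related their descent to the piecewise linearity of non-Archimedean Green's functions. The passage between finite generation and descent of b-divisors goes back to Vyacheslav Shokurov \cite{Shokurov}, and the easy implications above can be found in \cite{ELMNP}.

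The closest precedent for our argument is Kiran Kedlaya's resolution of turning points \cite{Ked1,Ked2}, which uses integrality and subharmonicity to control one particular function, the irregularity of a connection. Step~(D) below adapts the principle that a positive direct image with flat determinant is a vector bundle, which we learned from \cite{CP,HPS}. The products of Vandermonde determinants in Step~(C) are invariants of points on a rational normal curve, as in \cite{Gia}.

\medskip

In Section~\ref{sec:prelim} we collect what we need about valuations, trees and multiplier ideals. Section~\ref{sec:descent} proves Theorem~\ref{thm:descent} and deduces the Main Theorem, together with a version for currents. In Section~\ref{sec:mds} we use it to characterise Mori dream spaces.

\subsubsection*{Notations and Conventions}
The ground field $\kk$ is algebraically closed of characteristic $0$. A \emph{model} of a function field $K$ is a normal projective variety with function field $K$. We write $\Val(K)$ for the set of positive rational multiples of the valuations $\ord_E$, where $E$ is a prime divisor on a model.

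\section{Preliminaries}\label{sec:prelim}

Our references are \cite{Nakayama} for asymptotic multiplicities, \cite{BR} for the Berkovich line and \cite{Laz} for multiplier ideals.

\subsection*{Limit divisors}

We consider functions $\varphi\colon\Val(K)\to\RR$ with $\varphi(cv)=c\varphi(v)$. A $\QQ$-Cartier $\QQ$-divisor $D$ on a model $X$ defines such a function $\overline D\colon v\mapsto v(D)$. If $\varphi=\overline D$, we say that $\varphi$ \emph{descends} (to $X$). We say that $\varphi$ has \emph{bounded denominators} if all $\varphi(\ord_E)$ lie in $\frac1N\ZZ$ for some $N$.

\begin{definition}
Let $X$ be a smooth model of $K$. We call $\varphi$ a \emph{limit divisor} on $X$ if it is a pointwise limit of effective $\QQ$-divisors on $X$ of bounded degree. That is, there is a constant $C$ such that, for every finite $S\subset\Val(K)$ and $\eps>0$, some effective $\QQ$-divisor $D$ of degree at most $C$ satisfies $|v(D)-\varphi(v)|<\eps$ for $v\in S$.
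\end{definition}

A general member of a free linear system has value $0$ on $S$. Adding multiples of such members, we can arrange that all approximating divisors are $\QQ$-linearly equivalent to one fixed divisor. We refer to this as \emph{padding}.

\begin{lemma}\label{lem:examples}
Let $X$ be a smooth model. The following are limit divisors on $X$:
\begin{enumerate}
\item the function $\ord_E\mapsto o_E(R)$, for $R$ as in the introduction;
\item the function $\ord_E\mapsto\sigma_E(D)$, for $D$ pseudo-effective;
\item the difference $\overline{\mathbf P_X}-\mathbf P$, for a b-divisor $\mathbf P$ which is nef in the sense of \cite{DF}, that is, whose numerical class is a limit of nef Cartier classes.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take for each $v\in S$ a section which nearly attains the infimum. Raise these sections to a common degree and take a general linear combination. Then (2) follows by passing to the limit.

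For (3), approximate $\mathbf P$ by an ample rational class on a model $\mu\colon X'\to X$, and let $G$ be a general effective $\QQ$-divisor in this class. For $v\in S$ we have $v(\mu_*G)=v(\mu^*\mu_*G-G)$. This number depends continuously on the numerical class of the trace of $G$ on a fixed smooth model containing the divisors of $S$. So the divisors $\mu_*G$ are the required approximations.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\varphi$ be a limit divisor on $X$ with bounded denominators, and let $X'\to X$ be a smooth model. Then $\varphi_{X'}=\sum_{E\subset X'}\varphi(\ord_E)E$ is a finite sum and $\varphi\ge\overline{\varphi_{X'}}$. If a finite sum of such functions descends, then so does each summand.
\end{lemma}

\begin{proof}
If $\Sigma$ is a finite partial sum of $\varphi_{X'}$, then all sufficiently good approximations satisfy $D\ge(1-\eps)\Sigma$ on $X'$. This bounds the degree of $\Sigma$, hence its number of components, and gives $\varphi\ge\overline\Sigma$. If a sum descends to $X'$, then the inequality is an equality for the sum, and so for each summand.
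\end{proof}

\begin{lemma}\label{lem:finite}
Let $K'/K$ be a finite extension. If the pullback $v'\mapsto\varphi(v'|_K)$ descends, then so does $\varphi$.
\end{lemma}

\begin{proof}
We may assume that the extension is Galois with group $G$, and that the pullback is $\overline{D'}$ on a model $X'$ on which $G$ acts. Then $D'$ is invariant, so it is pulled back from a $\QQ$-Cartier $\QQ$-divisor on $X'/G$.
\end{proof}

\subsection*{The tree over a valuation}

Let $F$ be a function field and $v\in\Val(F)$. Extend $v$ to an algebraic closure $\overline F$, with valuation ring $\overline\OO_v$. Let $\HH_v$ be the set of valuations of $\overline F(y)$ of the form
\[
w_{a,r}\Bigl(\sum c_i(y-a)^i\Bigr)=\min_i\,(v(c_i)+ir),\qquad a\in\overline F,\ r\in\QQ.
\]
This is a tree with rational distances, in which $w_{a,r}$ and $w_{a,r'}$ are at distance $|r-r'|$. The points of $\PP^1(\overline F)$ are ends of it. We take $o=w_{0,0}$ as its root.

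For points or ends $x,x'$, let $[x,x']$ be the length of the common part of the paths from $o$ to $x$ and to $x'$. Put $|w|=[w,w]$. We say that $x$ lies \emph{beyond} $w$ if the path from $o$ to $x$ contains $w$. For $w\ne o$, the points of $\PP^1(\overline F)$ beyond $w$ form a disc in the coordinate $y$ or $1/y$.

For a binary form $f$ over $\overline F$, put $w(f)=w(f(1,y))-\deg f\cdot\min(0,w(y))$. This is the value of a local equation of $f$. Counting roots with multiplicity,
\begin{equation}\label{eq:roots}
w(f)=o(f)+\sum_{f(a)=0}[w,a].
\end{equation}

Each $w\in\HH_v$ restricts to an element of $\Val(F(y))$. As $v$ varies, we obtain all elements of $\Val(F(y))$ except the \emph{horizontal} ones, which are trivial on $F$.

\subsection*{Multiplier ideals and base change}

Fix $d\ge2$. For a smooth affine variety $U$ with function field $F$ and an effective $\QQ$-divisor $\Delta$ on $U\times\PP^1$, put
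\[
M(\Delta)=H^0\bigl(U\times\PP^1,\OO(d-2)\otimes\JJ(\Delta)\bigr).
\]
This is a module of binary forms of degree $d-2$ over $\OO(U)$.

Let $v=\ord_G$ for a prime divisor $G\subset U$. Then $w\in\HH_v$ has log discrepancy $1+|w|$ on $U\times\PP^1$. Indeed, $w$ becomes monomial after a finite base change, and such a base change preserves log discrepancies of the pair $(U\times\PP^1,G\times\PP^1)$ over the generic point of $G$. Suppose that the horizontal coefficients of $\Delta$ are less than $1$. Then a form $s$ over $F$ lies in $M(\Delta)$ at the generic point of $G$ if and only if
\begin{equation}\label{eq:mult}
w(s)+|w|+1>w(\Delta)\qquad\text{for all }w\in\HH_v.
\end{equation}

The next lemma is a form of the restriction theorem \cite[\S9.5]{Laz}. We include the proof.

\begin{lemma}\label{lem:basechange}
Let $\tau\colon U'\to U$ be a dominant morphism of smooth affine varieties. If $\Delta$ has degree less than $d$ on a general fibre $\PP^1$, then
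\[
M(\tau^*\Delta)\subset\OO(U')\cdot\tau^*M(\Delta).
\]
\end{lemma}

\begin{proof}
The statement is local on $U'$. Factor $\tau$ as $U'\to U'\times U\to U$. For the projection there is equality, since multiplier ideals commute with smooth pullback. The graph is locally a composition of inclusions of smooth principal divisors. So it suffices to treat such an inclusion $U_1\subset U$, where $H=U_1\times\PP^1$ is not contained in the support of $\Delta$ and $K_U$ is trivial.

Let $\mu\colon W\to U\times\PP^1$ be a log resolution of $\Delta+H$, let $H'$ be the strict transform of $H$, and put $P=\mu^*\OO(d)-\lfloor\mu^*\Delta\rfloor$. As $\OO(d)-\Delta$ is ample over $U$, Kawamata--Viehweg vanishing gives $H^1(W,K_W+P)=0$. Hence
\[
H^0(W,K_W+H'+P)\longrightarrow H^0(H',K_{H'}+P|_{H'})=M(\Delta|_H)
\]
is surjective. Its source lies in $H^0(W,K_W+\mu^*H+P)$, which an equation of $H$ identifies with $M(\Delta)$. Under this identification the map is restriction of forms.
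\end{proof}

\section{The descent theorem}\label{sec:descent}

\begin{theorem}\label{thm:descent}
A limit divisor with bounded denominators descends to some model. In particular, a nef b-divisor with bounded denominators is $\QQ$-Cartier.
\end{theorem}

\begin{proof}
The second statement follows from the first by Lemma~\ref{lem:examples}. We prove the first by induction on $n=\dim X$, the case $n=0$ being empty. Let $\varphi$ be the limit divisor.

\step{Setup}
We first reduce to $X_0=\PP^{n-1}\times\PP^1$. By Lemma~\ref{lem:finite} we may assume that $K$ is Galois over $\kk(X_0)$, that the group $G$ acts on $X$, and that $\pi\colon X\to X_0$ is a morphism. The divisor $\pi^*\pi_*D-\sum_{g\in G}g^*D$ vanishes for principal $D$. So after padding it is the same divisor $C$ for all approximations $D$ of $\varphi$. Hence the $\pi_*D$ converge to a limit divisor on $X_0$ whose pullback is $\sum g^*\varphi+\overline C$. It has bounded denominators, since ramification indices divide $|G|$. If it descends, so does $\varphi$, by Lemma~\ref{lem:sum}. So let $X=X_0$ and $F=\kk(\PP^{n-1})$.

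Let $\Sigma$ be the horizontal part of $\varphi_X$. Take any finite set of horizontal prime divisors containing the components of $\Sigma$. Deleting these from the approximations of $\varphi$ and padding, we obtain approximations of $\varphi-\overline\Sigma$. Replacing $\varphi$ by a multiple of $\varphi-\overline\Sigma$, we may assume:
\begin{itemize}
\item $\varphi(\ord_E)\in\ZZ$ for all $E$, and $\varphi$ vanishes on horizontal valuations;
\item for fixed integers $e$ and $d\ge2$, $\varphi$ is a limit of divisors $\frac1k\dv f$, with $f$ of bidegree $(ke,kd)$;
\item these \emph{approximants} $f$ can be chosen prime to any given non-zero binary form over $F$.
\end{itemize}
For $n=1$ this means $\varphi=0$, so let $n\ge2$. Given $v\in\Val(F)$, we trivialise $\OO_{\PP^{n-1}}(1)$ at its centre. Then $f$ becomes a binary form with $w(f)=w(\dv f)$ for $w\in\HH_v$.

\step{Step (A): Over each valuation there are $d$ discs}
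Let $v\in\Val(F)$ have value group $\ZZ$. The strict henselisation of $F$ at $v$ has a unique extension $F^{(l)}\subset\overline F$ of each degree $l$, with value group $\frac1l\ZZ$. Put $q=(d!)^2$. We claim that there are points $B_1,\dots,B_d\in\HH_v$, not necessarily distinct, with
\begin{equation}\label{eq:discs}
\varphi(w)=\varphi(o)+\sum_{i=1}^d[w,B_i]\qquad\text{for all }w\in\HH_v.
\end{equation}
Moreover $|B_i|\in\frac1q\ZZ$, and there is a point of $\PP^1(F^{(d!)})$ beyond each $B_i$.

\smallskip
First we show that slopes are integers. Let $g(r)$ be the value of $\varphi$ at distance $r$ from $o$ on the path to some $a\in\PP^1(F^{(l)})$. By \eqref{eq:roots}, $g$ is concave with slopes in $[0,d]$. By integrality, $g(r)\in\frac1l\ZZ+r\ZZ$. If $r=\frac{i}{lj}$ and $r'=\frac{i'}{lj'}$ with $i'j-ij'=1$, then
\[
\frac{g(r')-g(r)}{r'-r}=ljj'\bigl(g(r')-g(r)\bigr)\in\ZZ.
\]
Every rational number has such neighbours arbitrarily close on both sides. Hence $g$ is piecewise linear, with finitely many pieces and integer slopes. Evaluating a piece at two points with coprime $j$ shows that its constant term lies in $\frac1l\ZZ$. So the breakpoints lie in $\frac1{l\,d!}\ZZ$.

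For $w\neq o$, let $m(w)$ be the slope of $\varphi$ just before $w$ on the path from $o$, and put $m(o)=d$. For an approximant $f$, let $k\,m_f(w)$ be the number of its roots beyond $w$. By concavity, $m_f\to m$ at interior points of any segment on which $\varphi$ is linear. Consequently
\begin{equation}\label{eq:super}
\sum_i m(w_i)\le m(w)
\end{equation}
whenever the $w_i$ lie beyond $w$ and none of them lies beyond another. So the subtree $\TT_v=\{w\mid m(w)\ge1\}$ is a union of at most $d$ chains starting at $o$.

Next, $\TT_v$ is bounded. Let $w'$ lie just before a point of $\TT_v$. Choose coprime approximants $f_1,f_2$ with the same $k$, each having at least $k/2$ roots beyond $w'$. Their resultant $h$ is a non-zero form of degree $2k^2de$ on $\PP^{n-1}$, and
\[
v(h)\ge\sum_{f_1(a)=0=f_2(b)}[a,b]\ge k^2|w'|/4.
\]
On the other hand $v(h)\le C_v\deg h$ for a constant $C_v$, as one sees by taking degrees on a model on which $v$ is a divisor. This bounds $|w'|$.

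Finally, each chain has an endpoint in $\HH_v$. By \eqref{eq:super}, a point $w\in\TT_v$ has at most $d$ conjugates over $F^{(1)}$. So it is fixed by the Galois group of $F^{(d!)}$. Averaging the conjugates of a point of its disc gives a point $a_w\in\PP^1(F^{(d!)})$ beyond $w$. Let $\rho>0$ be the supremum of $|w|$ on a maximal chain. Choose $w$ in the chain such that the interval $[|w|,\rho)$ misses $\frac1{d!}\ZZ$. For all later $w'$ in the chain we have $[a_w,a_{w'}]\ge|w|$, hence $[a_w,a_{w'}]\ge\rho$. So the chain lies on the path to $a_w$, and ends at the last breakpoint of that path.

Thus $\TT_v$ is a finite tree, and its branch points and the breakpoints of $\varphi$ are at distances in $\frac1q\ZZ$ from $o$. List each $w\in\TT_v$ with multiplicity $m(w)$ minus the sum of the slopes leaving $w$ away from $o$. These multiplicities are non-negative by \eqref{eq:super} and add up to $d$. This gives \eqref{eq:discs}.

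We write $t(w)$ for the distance from $w$ to $\TT_v$. Note that $\varphi$ is constant on every path leaving $\TT_v$. All these notions extend to arbitrary $v\in\Val(F)$ by scaling.

\step{Step (B): The discs define a lattice}
Let $\Lambda_v$ be the $\overline\OO_v$-module of binary forms $s$ of degree $d-2$ over $\overline F$ with
\[
w(s)+|w|\ge\varphi(w)\qquad\text{for all }w\in\HH_v.
\]
As $w(s)$ does not decrease along paths leaving $\TT_v$, such a form even satisfies
\begin{equation}\label{eq:gain}
w(s)+|w|\ge\varphi(w)+t(w).
\end{equation}

Choose $b_i\in\PP^1(F^{(q)})$ beyond $B_i$, such that the path to $b_i$ leaves $\TT_v$ at $B_i$, and these $d$ paths leave in different directions. This is possible by Step~(A), since the residue field is infinite. Then $[b_i,b_j]=[B_i,B_j]$ for $i\ne j$. Let $\ell_i$ be a linear form over $F^{(q)}$ vanishing at $b_i$, with $o(\ell_i)=0$. Choose $\gamma\in F$ with $v(\gamma)=\varphi(o)$, and put
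\[
s_{ij}=\gamma\det(\ell_i,\ell_j)\prod_{l\ne i,j}\ell_l\qquad(i\ne j).
\]
Since $v(\det(\ell_i,\ell_j))=[b_i,b_j]$, we get
\begin{equation}\label{eq:sij}
w(s_{ij})+|w|=\varphi(o)+\sum_l[w,b_l]+\bigl([b_i,b_j]+|w|-[w,b_i]-[w,b_j]\bigr).
\end{equation}
The last bracket is the distance from $w$ to the line joining $b_i$ and $b_j$. So $s_{ij}\in\Lambda_v$, and the defining inequality is an equality at $w=B_i$.

The forms $s_{1d},\dots,s_{d-1,d}$ are a Lagrange basis for the points $b_1,\dots,b_{d-1}$. If $s=\sum\rho_is_{id}$, then $\rho_i=s(b_i)/s_{id}(b_i)$. Using primitive coordinates for $b_i$, we have $v(s(b_i))\ge B_i(s)$ and $v(s_{id}(b_i))=B_i(s_{id})$. Therefore
\begin{equation}\label{eq:coeff}
v(\rho_i)\ge B_i(s)+|B_i|-\varphi(B_i).
\end{equation}
Hence the $s_{id}$ form a basis of $\Lambda_v$. Their determinant with respect to the monomials is $\pm\gamma^{d-1}\prod_{i<j}\det(\ell_i,\ell_j)$. Its value is
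\[
\delta(v)=(d-1)\varphi(o)+\sum_{i<j}[B_i,B_j].
\]
By Step~(A), the function $\delta$ on $\Val(F)$ has bounded denominators. Note also that $\Lambda_v$ is contained in the module of all forms over $\overline\OO_v$, with equality if $\delta(v)=0$.

\step{Step (C): The discriminant $\delta$ is a limit divisor}
We first improve the approximants. We claim that for a finite set $S\subset\Val(F)$ and $\eps>0$ there is an approximant with
\begin{equation}\label{eq:good}
\bigl|\tfrac1kw(f)-\varphi(w)\bigr|\le\eps\,(1+t(w))\qquad\text{for all }v\in S,\ w\in\HH_v.
\end{equation}

Fix a small rational $\eta>0$ and choose approximants $f_1,\dots,f_N$ successively. Let $P_j$ be the finite set of points with $t=\eta$ on the paths to the roots of $f_j$, for all $v\in S$. We require the error of $f_j$ to be at most $\eta^2$ on $P_1\cup\dots\cup P_{j-1}$ and on the trees $\TT_v$. For the trees a finite net suffices, because all functions involved are $d$-Lipschitz. Taking powers, we may assume that all $f_j$ have the same $k$. The difference $\frac1kw(f_j)-\varphi(w)$ is at least $-\eta^2$ everywhere. It is at most
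\begin{itemize}
\item $\eta^2+d\eta$, if $w$ lies beyond no point of $P_j$;
\item $\eta^2+2\eta\,t(w)$, if $w$ lies beyond a point of $P_i$ with $i<j$, by concavity;
\item $\eta^2+d\,t(w)$ in any case.
\end{itemize}
For a given $w$, at most one index $j$ falls under neither of the first two cases. So the product $f_1\cdots f_N$ satisfies \eqref{eq:good} for small $\eta$ and large $N$. Letting $w$ tend to a root in \eqref{eq:good}, we also see that the horizontal coefficients of $\frac1k\dv f$ are at most $\eps$.

\smallskip
Now take $f$ as in \eqref{eq:good} and factor it into linear forms $\lambda_1,\dots,\lambda_{kd}$ over $\overline F$. For a partition $\Pi$ of the factors into $k$ blocks of size $d$, let $V_\Pi$ be the product of the $\det(\lambda_i,\lambda_j)$ over all pairs $i<j$ in a common block. It has degree $d-1$ in each factor. For general constants $c_\Pi\in\kk$ put
\[
h=\prod_{\sigma\in S_{kd}}\sigma\Bigl(\sum_\Pi c_\Pi V_\Pi\Bigr).
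\]
By symmetry, $h$ is a homogeneous polynomial of degree $(d-1)(kd)!$ in the coefficients of $f$. So it is a form of degree $ke(d-1)(kd)!$ on $\PP^{n-1}$. For $v\in S$ we have $v(h)=(kd)!\min_\Pi v(V_\Pi)$.

We compute this minimum. Let $n_\Pi(w)$ be the number of pairs of roots beyond $w$ which lie in a common block. Integrating with respect to length on the tree,
\[
v(V_\Pi)=(d-1)o(f)+\int n_\Pi .
\]
Let $Q$ be the piecewise linear function interpolating $\binom x2$ at the integers. By convexity $n_\Pi\ge kQ(m_f)$, with equality at $w$ if the roots beyond $w$ are spread as evenly as possible over the blocks. One partition achieves this for all $w$: order the roots so that those beyond any given point are consecutive, and deal them out cyclically. Therefore
\[
\frac{v(h)}{k\,(kd)!}=(d-1)\frac{o(f)}k+\int Q(m_f),
\qquad\text{while}\qquad
\delta(v)=(d-1)\varphi(o)+\int_{\TT_v}Q(m).
\]
As $\eps\to0$, we have $m_f\to m$ almost everywhere on $\TT_v$. Outside $\TT_v$ the integrand vanishes unless $m_f>1$. At such a point \eqref{eq:good} gives $t-\eps\le\eps(1+t)$, so $t\le3\eps$ for small $\eps$. These points form at most $d$ segments, and their contribution tends to $0$. So the divisors $\dv h/(k\,(kd)!)$, of degree $e(d-1)$, converge to $\delta$.

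\step{Step (D): After taking roots, the lattices come from a sheaf}
By induction, $\delta$ descends to a smooth model $Y\to\PP^{n-1}$. We may assume that $\delta_Y$ has simple normal crossing support. By Kawamata's covering lemma \cite[Prop.~4.1.12]{Laz}, there is a finite cover $Y'\to Y$, with $Y'$ smooth, whose ramification indices over the components of $\delta_Y$ are divisible by $q$. Let $F'=\kk(Y')$, and keep the notation $\varphi$, $\delta$, $\Lambda_v$ for valuations of $F'$.

For $U\subset Y'$ open, let $\EE(U)$ consist of the forms over $F'$ which lie in $\Lambda_{\ord_G}$ for all prime divisors $G\subset U$. This is a coherent subsheaf of $\OO_{Y'}^{d-1}$, cut out by conditions at the finitely many components of $\delta_{Y'}$. We claim that
\begin{equation}\label{eq:coherent}
\Lambda_v=\overline\OO_v\cdot\EE(U)
\end{equation}
for every $v\in\Val(F')$ and every small affine neighbourhood $U$ of the generic point of its centre.

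Choose a finite extension $F''$ of $F'$ over which a basis of $\Lambda_v$ is defined. Rescale $v$ so that it is $\ord_{G''}$ on $F''$, for a prime divisor $G''$ on a smooth affine variety $U''$ with function field $F''$ and a morphism $\tau\colon U''\to U$. Choose $0\ne u\in\OO(U)$ vanishing on the support of $\delta_{Y'}$, and rational numbers $0<\eps\ll\eta$ with $\eta\,v(u)<\frac12$. Take $f$ satisfying \eqref{eq:good} for $v$ and for the components of $\delta_{Y'}$. On $U\times\PP^1$ put
\[
\Delta=\frac{1-\eps}k\dv f+\eta\dv u.
\]

If $s\in\Lambda_v$ is defined over $F''$, then \eqref{eq:good} and \eqref{eq:gain} give
\[
w(\Delta)\le\varphi(w)+\eps(1+t(w))+\tfrac12<w(s)+|w|+1\qquad\text{for all }w\in\HH_v.
\]
By \eqref{eq:mult}, $s$ lies in $M(\tau^*\Delta)$ at the generic point of $G''$. Lemma~\ref{lem:basechange} now yields $\Lambda_v\subset\overline\OO_v\cdot M(\Delta)$.

Next let $s\in M(\Delta)$, and let $G$ be a component of $\delta_{Y'}$ meeting $U$. At the points $B_i$ over $\ord_G$ we have
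\[
B_i(\Delta)\ge(1-\eps)(\varphi(B_i)-\eps)+\eta\ge\varphi(B_i).
\]
By \eqref{eq:mult} and \eqref{eq:coeff}, the coordinates of $s$ in the basis $(s_{id})$ satisfy $\ord_G(\rho_i)>-1$. By the choice of $Y'$, this basis is defined over the strict henselisation of $F'$ at $G$, whose value group is $\ZZ$. Hence $\ord_G(\rho_i)\ge0$. This shows $M(\Delta)\subset\EE(U)$, and so $\Lambda_v\subset\overline\OO_v\cdot\EE(U)$.

Finally, the determinant of any $d-1$ elements of $\EE(U)$ vanishes at least on the divisor $\delta_{Y'}$. Since $\delta$ descends to $Y'$, its value at $v$ is at least $\delta(v)$. A lattice strictly containing $\Lambda_v$ would have a determinant of smaller value. This proves \eqref{eq:coherent}.

\step{Conclusion}
We apply the above to $c\varphi$ for $c=2,3$, with $cd$ in place of $d$. The discs of $c\varphi$ are the $B_i$, each repeated $c$ times. We obtain lattices $\Lambda_v^{(c)}$ and coherent sheaves $\EE^{(c)}$ of binary forms. These forms generate ideal sheaves $\mathfrak e_c$, which we pull back to $Z\times\PP^1$ for a common generically finite cover $Z$ of $\PP^{n-1}$.

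Fix $w\in\HH_v$. In Step~(B) we can choose the $b_i$ so that, in addition, $[w,b_i]=[w,B_i]$. The $s_{ij}$ generate the lattice, so \eqref{eq:coherent} and \eqref{eq:sij} give
\[
w(\mathfrak e_c)=c\,\varphi(w)+\min_{1\le i,j\le d}\bigl([B_i,B_j]-[w,B_i]-[w,B_j]\bigr).
\]
Here $i=j$ is allowed for both values of $c$, because every disc is repeated. So the minimum does not depend on $c$, and
\[
\varphi(w)=w(\mathfrak e_3)-w(\mathfrak e_2).
\]
For horizontal $w$ all three terms vanish. Hence the pullback of $\varphi$ descends to the normalised blow-up of $\mathfrak e_2\mathfrak e_3$. By Lemma~\ref{lem:finite}, $\varphi$ descends.
\end{proof}

\begin{proof}[Proof of Main Theorem]
We may assume that $X$ is smooth.

(1) Let $\mu\colon X'\to X$ be a smooth model and $N=\sum_{E\subset X'}\sigma_E(D)E$. By \cite[Ch.~III]{Nakayama}, we have $\sigma_E(\mu^*D-N)=\sigma_E(D)-\ord_E(N)$ for all $E$ over $X'$, and a pseudo-effective divisor is nef exactly when all its $\sigma_E$ vanish. So $D$ has a rational Zariski decomposition on $X'$ if and only if $\ord_E\mapsto\sigma_E(D)$ descends to $X'$. A function which descends has bounded denominators. The converse is Lemma~\ref{lem:examples} together with Theorem~\ref{thm:descent}.

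(2) If $R$ is generated by sections $s_i$ of degrees $m_i$, then $o_E(R)=\min_i\ord_E(s_i)/m_i$. Conversely, suppose that the infima are attained and have a common denominator. By Theorem~\ref{thm:descent} there is a $\QQ$-divisor $N$ on a smooth model $\mu\colon X'\to X$ with $o_E(R)=\ord_E(N)$ for all $E$. In particular $\dv(s)-mN$ is effective for $0\ne s\in R_m$.

Let $E$ be the exceptional divisor of the blow-up of a point $x\in X'$. For a section $s$ attaining $o_E(R)$, the divisor $\dv(s)-mN$ misses $x$. So finitely many $s_1,\dots,s_r\in R$ of a common, sufficiently divisible degree $m$ generate the line bundle $m(\mu^*D-N)$. The section ring of this bundle is finite over $\kk[s_1,\dots,s_r]$ and contains $\bigoplus_jR_{jm}$. Hence $R$ is integral over $\kk[s_1,\dots,s_r]$. Since $R$ is a domain with finitely generated fraction field, it is a finite module over this algebra.
\end{proof}

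Theorem~\ref{thm:descent} also applies to transcendental base loci.

\begin{corollary}
Let $T$ be a closed positive $(1,1)$-current on a complex projective manifold $X$. Suppose that the generic Lelong numbers $\nu_E(T)$ of its pullbacks, along all prime divisors $E$ over $X$, are rational with a common denominator. Then there is a resolution $\mu\colon X'\to X$ with $\mu^*T=[N]+T'$, where $N$ is an effective $\QQ$-divisor and $T'$ is a closed positive current whose Lelong numbers vanish everywhere.
\end{corollary}

\begin{proof}
Adding a K\"ahler form does not change Lelong numbers. So for the purpose of computing them we may assume that $T\in c_1(A)$ for a line bundle $A$. By Nadel vanishing, $\JJ(mT)\otimes\OO(mA+H)$ is globally generated for a fixed $H$ and all $m$. By Demailly's approximation theorem, $\ord_E(\JJ(mT))/m\to\nu_E(T)$; see \cite{BFJ}. So $\ord_E\mapsto\nu_E(T)$ is a limit divisor, and it descends to a divisor $N$ on some $X'$. Siu's decomposition of $\mu^*T$ gives the claim.
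\end{proof}

We close the section by following the proof in an example and testing the hypotheses.

\begin{example}
Let $\varphi(w)=\min\bigl(w(y_1^2-u_1y_0^2),\,w(u_2y_0^2)\bigr)$, the base locus of a pencil on $\mathbb A^2\times\PP^1$. Here $d=2$. Let $v$ be centred on $\mathbb A^2$, with $\alpha=v(u_1)$ and $\beta=v(u_2)$.

If $\beta\ge\alpha$, the two discs are $w_{a,r}$ with $a=\pm\sqrt{u_1}$ and $r=\beta-\alpha/2$. If $\beta\le\alpha$, both equal $w_{0,\beta/2}$. So $\delta(v)=\frac12\min(\alpha,\beta)$, and $\Lambda_v$ consists of the constants of value at least $\delta(v)$. In Step~(D) we blow up the origin of $\mathbb A^2$ and then take a root of the exceptional curve. Without a root, \eqref{eq:coherent} would fail.
\end{example}

\begin{remark}
The group $\frac1N\ZZ$ cannot be replaced by an arbitrary finitely generated subgroup of $\RR$, even if one allows descent to an $\RR$-divisor. The limit divisor on $\PP^2$ given by $\min(v(x),\sqrt2\,v(y))$ over the origin, and by $0$ elsewhere, is a counterexample. The bound on degrees cannot be dropped either, as $v\mapsto\sum_iv(\mathfrak m_{x_i})$ shows for infinitely many points $x_i\in\PP^2$.
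\end{remark}

\begin{remark}
Both conditions in part (2) of the Main Theorem are needed. Example~\ref{ex:parabola} shows this for the denominators. For a nef and big divisor which is not semiample, such as Zariski's example \cite{Zariski}, all $o_E$ vanish but some are not attained.
\end{remark}

\section{An application to Mori dream spaces}\label{sec:mds}

Let $X$ be a normal $\QQ$-factorial projective variety of dimension $n$ with finitely generated class group. It is a \emph{Mori dream space} if its Cox ring is finitely generated. Fix an ample Cartier divisor $H$ and put $\deg D=D\cdot H^{n-1}$.

\begin{definition}
For a prime divisor $E$ over $X$, let $C_E\subset\Cl(X)_\RR\times\RR$ be the convex cone generated by $(0,1)$ and by the points $([D],\ord_E(D))$, where $D$ runs through the effective divisors on $X$. We do not take its closure.
\end{definition}

\begin{theorem}\label{thm:mds}
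The variety $X$ is a Mori dream space if and only if there is an integer $N>0$ such that every cone $C_E$ is generated by $(0,1)$ and by points $(c,m)\in\Cl(X)\times\ZZ$ with $\deg c=N$.
\end{theorem}

\begin{proof}
Suppose that the Cox ring is generated by the sections of non-zero effective divisors $D_1,\dots,D_r$. The order of a homogeneous polynomial in these sections is at least the least order of its monomials. So $C_E$ is generated by $(0,1)$ and the $([D_i],\ord_E(D_i))$. It suffices to choose $N$ such that all $(N/\deg D_i)D_i$ are Cartier.

For the converse, note that only finitely many points $c_1,\dots,c_r\in\Cl(X)_\RR$ are integral, pseudo-effective and of degree $N$. So each $C_E$ is rational polyhedral, and the effective cone is spanned by some of the $c_i$. The lower boundary of $C_E$ is the graph of $o_E$, and its faces project to cones spanned by subsets of the $c_i$. There are finitely many such cones. Hence there is a single rational simplicial fan, with support the effective cone, on whose cones all the functions $o_E$ are linear.

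Let $L$ be a Cartier divisor on a ray of this fan. The rational point $([L],o_E(L))$ lies in $C_E$. It is therefore a non-negative rational combination of points $([D],\ord_E(D))$, so the infimum $o_E(L)$ is attained. Moreover $o_E(L)=\sum a_im_i$ with $m_i\in\ZZ$, where $[L]=\sum a_ic_i$ is one of the finitely many expressions of $[L]$ in linearly independent $c_i$. So the $o_E(L)$ have a common denominator. By the Main Theorem, the section ring of $L$ is finitely generated.

Let $L_1,\dots,L_s$ span a cone of the fan. After passing to multiples, we can write $\mu^*L_j=P_j+N_j$ on a common resolution, where $P_j$ is free and $\ord_E(N_j)=o_E(L_j)$ for all $E$. By linearity of the $o_E$,
\[
\bigoplus_{a\in\mathbb N^s}H^0\Bigl(\sum a_jL_j\Bigr)=\bigoplus_{a\in\mathbb N^s}H^0\Bigl(\sum a_jP_j\Bigr).
\]
This algebra is finitely generated by Zariski's lemma \cite[Lem.~2.8]{HK}. Every homogeneous element of the Cox ring has a power in one of these finitely many algebras. The Cox ring is a domain \cite[Thm.~1.5.1.1]{ADHL} with finitely generated fraction field. So it is finite over the subalgebra which they generate.
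\end{proof}

\begin{remark}
In Theorem~\ref{thm:mds}, a generator $(c,m)$ of $C_E$ need only be realised by a $\QQ$-divisor. This divisor may depend on $E$, and no bound is assumed on the multiple which makes it integral. The conclusion is that finitely many divisors serve for all $E$ at once.
\end{remark}

\end{document}
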